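\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\F{\mathcal F}\def\M{\mathcal M}\def\Hh{\mathcal H}\def\Nn{\mathcal N}
\def\FIM{\mathcal I_{\mathcal H}}\def\Cov{\mathrm{Cov}}
\def\dfl#1{\lfloor #1\rfloor_2}\def\dce#1{\lceil #1\rceil_2}

\title{Steady states and path-space sensitivity bounds for driven lattice gases in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Long-time sensitivity bounds presuppose a steady state that depends smoothly on the model parameters. For infinite driven systems with a conservation law, even the existence of an ergodic steady state at a prescribed density is a long-standing problem: there is no formula for it and no spectral gap. We solve this problem in dimensions $d\ge3$ for small perturbations of symmetric exclusion by order-preserving local rules, with no symmetry, reversibility or gradient assumption. At every density there is exactly one translation-ergodic steady state, and product measures converge to it at a polynomial rate. Its local expectations are continuously differentiable in the rates, are governed by a convergent response formula, and satisfy the path Fisher information bound per unit volume. The class contains an open set of finite-range exclusion processes. It also contains the Katz--Lebowitz--Spohn model with weak repulsion, Arrhenius rates and a small fixed field, for which we deduce the Green--Kubo formula in infinite volume.
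\end{abstract}

\section{Introduction}

This paper constructs the steady states of a class of infinite driven lattice gases and proves that they respond linearly to changes in the rates. Our starting point is the inequality of Dupuis, Katsoulakis, Pantazis and Plech\'a\v{c} \cite{DKPP},
\begin{equation}\label{eq:DKPP}
|S_{f,v}(\mu^\theta)|\le\sqrt{\tau(f)}\,\sqrt{v^T\FIM(P^\theta)v}.
\end{equation}
It bounds the derivative of a stationary expectation in the parameter direction $v$ in terms of an integrated autocorrelation time and the path Fisher information matrix. Only the local rates enter that matrix, which makes \eqref{eq:DKPP} suitable for nonequilibrium models. However, uniqueness and smoothness of $\mu^\theta$ and finiteness of $\tau(f)$ are hypotheses there. General long-time results rely on a spectral gap, functional inequalities or Lyapunov functions \cite{HM,BR}. Information bounds that scale with the volume are available for Gibbs measures \cite{KRW}.

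None of this applies to the driven lattice gas of Katz, Lebowitz and Spohn (KLS) \cite{KLS}, a standard model of a system far from equilibrium. Conservation of particles rules out a gap. The steady states are not explicit, and their correlations are predicted to decay like a power even at high temperature \cite{ZWLV}. The transport theory of such systems \cite{Spohn,ELS} assumes a smooth family of ergodic steady states, one for each density. The rigorous information is much weaker. For attractive systems, Liggett's coupling method \cite{Liggett} shows that the extremal translation-invariant steady states are indexed by a closed set of densities; see Gobron and Saada \cite{GS} for exclusion processes on $\Z^d$. Whether this set is the whole interval is stated as an open problem in \cite{BGRS}, already on $\Z$. A gap in it would mean phase separation.

We consider generators $L^\theta$ obtained by adding to symmetric exclusion finitely many order-preserving local rules, at small rates $\theta=(\theta_m)$. For $d\ge3$ we prove that every density $\rho\in[0,1]$ carries a unique ergodic steady state $\mu^\theta_\rho$ (Theorem~\ref{thm:steady}). For the Bernoulli measure $\pi_\rho$ and local $f$,
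\[
|\pi_\rho P^\theta_t(f)-\mu^\theta_\rho(f)|\le C_f\,t^{-0.55}.
\]
We then show that $\theta\mapsto\mu^\theta_\rho(f)$ is $C^1$ (Theorem~\ref{thm:response}). If $c^\theta$ are the jump rates and $f_z$ the translates of $f$, its derivative is
\begin{equation}\label{eq:response}
S_{f,v}(\mu_\rho^\theta)=\sum_y\mu^\theta_\rho\big[v\cdot\nabla_\theta c^\theta(0,y,\cdot)\,W_y\big],\qquad
W_y(\eta)=\int_0^\infty\sum_z\big[P^\theta_tf_z(\eta^{0y})-P^\theta_tf_z(\eta)\big]dt .
\end{equation}
Moreover \eqref{eq:DKPP} holds with both factors finite when taken per unit volume. These statements hold around steady states that carry a current. At equilibrium they give the Green--Kubo formula for the repulsive KLS model, with the field sent to zero after the volume and the time have been sent to infinity (Corollary~\ref{cor:KLS}). We know of no earlier result of this kind for an open class of finite-range driven exclusion processes.

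The proof is an induction on the time scale $t$. Its central statement is that two copies of the process of age about $t$, driven by the same noise, are ordered once their densities differ by $t^{-0.55}$. Since $0.55>1/2$, this controls the drift of a second-class particle on the diffusive scale. Diffusive estimates for that particle bound the density fluctuations by roughly $t^{-d/4}$. Since $d/4>0.55$, this gives the ordering at the next scale. Each pass through the loop weakens the probability bounds, and a resampling argument restores them.

Several ingredients are borrowed. The induction is in the spirit of the renormalization of Bricmont and Kupiainen \cite{BK1,BK2}, although here the environment has no mixing known in advance. Ordering two copies by matching particles, at the cost of a small change in density, was done for symmetric exclusion by Baldasso and Teixeira \cite{BT}; see also \cite{CKR}. Alternating regularity and concentration estimates is familiar from stochastic homogenization \cite{GO}, and our dyadic martingale decomposition is modeled on \cite{MW}.

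The restrictions are essential to the proof. We do not treat $d\le2$, large perturbations, or the ferromagnetic KLS model, whose dynamics does not preserve order.

\section{Order-preserving lattice gases}

\subsection{Rules and the graphical construction}
Throughout, $d\ge3$. A configuration is a set $\eta\subset\Z^d$, identified with its indicator function. Sites outside $\eta$ are holes, $\eta^{xy}$ is $\eta$ with the values at $x,y$ exchanged, and $B(r)$ is the ball of radius $r$ about the origin.

\begin{definition}
A \emph{rule} is a map $m$ on configurations that reads and changes only a fixed finite set of sites, moves at most one particle, and satisfies $m\eta\subset m\xi$ whenever $\eta\subset\xi$. Its translate by $x$ is $m_x$.
\end{definition}

The basic example is the \emph{arrow} $a_{xy}$, which moves a particle from $x$ to $y$ when possible. Fix a finite family $\M$ of rules. For $\theta\in[0,1]^\M$ let
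\begin{align*}
L^\theta f(\eta)&=\sum_{|x-y|=1}[f(a_{xy}\eta)-f(\eta)]+\sum_{x}\sum_{m\in\M}\theta_m[f(m_x\eta)-f(\eta)]\\
&=\sum_{x,y}c^\theta(x,y,\eta)[f(\eta^{xy})-f(\eta)],
\end{align*}
where $c^\theta(x,y,\eta)$ is the rate of a jump from $x$ to $y$. The semigroup is $P_t=P_t^\theta$.

Attach a Poisson process of \emph{marks} to each term in the first line. Marks of the first sum are called arrows. Applying the marks in order defines a flow $\Phi_{s,t}$ on all configurations at once, and we write $\eta_t=\Phi_{0,t}\eta$. The flow preserves inclusions and conserves particles. Comparison with $\eta\cup\xi$ therefore gives
\begin{equation}\label{eq:contr}
|\Phi_{s,t}\eta\setminus\Phi_{s,t}\xi|\le|\eta\setminus\xi| .
\end{equation}
In particular, inserting or removing a mark changes each later configuration by moving at most one particle. We use freely the \emph{finite speed} of the flow: the probability that a chain of marks carries information from a given site over a distance $Ct+r$ in time $t$ is at most $Ce^{-r}$.

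A \emph{field} started at an integer time $s$ is a family of independent uniform labels $U(x)\in[0,1]$, together with the configurations $\zeta^\rho_t=\Phi_{s,t}\{x:U(x)\le\rho\}$. Its age at time $t$ is $t-s$. For $\rho\in[0,1]$, the configuration $\zeta_t^\rho$ has mean density $\rho$. Different fields have independent labels and use the same marks. A \emph{deletion} at an integer point $(n,x)$ empties the site $x$ at time $n$ in all fields started earlier.

\subsection{Second-class particles}
For a hole $x$ of $\eta$, the \emph{walker} from $x$ in the background $\eta$ is the unique site $X_t$ of $\Phi_{0,t}(\eta\cup\{x\})\setminus\eta_t$. Call an arrow \emph{hidden} if it joins two holes of $\eta_t$. Let $\Hh^\eta$ be the $\sigma$-field generated by all other marks.

\begin{lemma}\label{lem:walker}
{\rm(i)} Given $\Hh^\eta$, the walker is a Markov chain. Its kernel $G^\eta_{s,t}(x,y)$ is a function of $\eta_s$ and the marks in $(s,t]$. Two walkers in the same background are conditionally independent until they meet, and coincide afterwards.

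{\rm(ii)} Let $\eta^i=\eta\cup\{x_1,\dots,x_i\}$ for distinct holes $x_i$, and let $X^i$ be the walker from $x_i$ in $\eta^{i-1}$. Then $\eta^k_t\setminus\eta_t=\{X_t^1,\dots,X_t^k\}$, the $\sigma$-fields $\Hh^{\eta^i}$ increase, and the variables $\varphi(X^i_t)-G^{\eta^{i-1}}_{0,t}\varphi(x_i)$ are martingale differences.
\end{lemma}
\begin{proof}
Whether an arrow is hidden is decided by the earlier marks that are not hidden. Replacing the hidden arrows by those of an independent copy changes neither $(\eta_t)$ nor the law of the marks. So, given $\Hh^\eta$, the hidden arrows form a Poisson process. The walker follows the hidden arrows that leave its site and is moved in a prescribed way by the other marks. This proves (i). An arrow hidden for $\eta^i$ is hidden for $\eta^{i-1}$, so $\Hh^{\eta^i}$ determines both trajectories. This proves (ii).
\end{proof}

\section{Transient estimates at a single time scale}\label{sec:scale}

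\subsection{Regular configurations and the induction hypotheses}
Fix
\[
\alpha=0.55,\quad \kappa=\frac1{25d},\quad a=\frac{\kappa}{d+3},\quad\gamma=\frac a2,\quad\sigma=\frac{\gamma}{20d},\quad\beta=\alpha-\sigma .
\]
Let $\delta>0$ be sufficiently small in terms of these numbers and $\M$, and put $\lambda=\sigma\delta/(20d+40)$. Write $\dfl t$ and $\dce t$ for the roundings of $t$ to a power of two. Set $\rho_t=\frac12+t^{-1/4}$ and $p_t=\exp(-\log^3t)$. Densities above $1/2$ will be handled by particle--hole symmetry. Until Section~\ref{sec:steady}, times are integers unless stated otherwise.

\begin{definition}
Let $T$ be dyadic. A configuration $\eta$ is \emph{$(T,\rho)$-regular} if
\[
\P\big(x\in\eta_n\setminus\zeta_n^{\rho+t^{-\beta}}\big)+\P\big(x\in\zeta_n^{\rho-t^{-\beta}}\setminus\eta_n\big)\le p_T
\]
for all dyadic $t\in[T^\delta,T/2]$, all $n\in[t,4T]$ and all $x\in B(T^2)$, where $\zeta$ is a field started at time $n-t$. It is regular \emph{at $z$} if its translate by $-z$ is regular.
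\end{definition}

We propagate three statements, each required for all $\rho\in[0,\rho_t]$. Below, $\mathcal W_1$ is the Wasserstein distance.
\begin{description}
\item[$(D_t)$] For any two fields $\zeta,\tilde\zeta$ started in $[-t,0]$, with at most one deletion at a deterministic point,
\[
\P\big(0\in\zeta^\rho_t\setminus\tilde\zeta^{\rho+t^{-\alpha}}_t\big)\le\exp(-t^\lambda).
\]
\item[$(H_t)$] There is a probability measure $\nu_t$, supported within $t^{1/2+3\delta}$ of its mean and satisfying $\|t^{-1}\Cov(\nu_t)-2I\|\le1-t^{-\gamma/3}$, such that $\E\,\mathcal W_1(G^\eta_{0,t}(0,\cdot),\nu_t)\le t^{1/2-a}$ for every $(t,\rho)$-regular $\eta\not\ni0$.
\item[$(M_t)$] In a $(t,\rho)$-regular background, walkers from holes $0$ and $y\in B(t^{1/4})$ meet by time $t$ with probability at least $t^{-d}$.
\end{description}

\begin{theorem}[Multiscale estimate]\label{thm:multi}
There are $T_1$ and $\varepsilon>0$ such that $(D_t)$, $(H_t)$ and $(M_t)$ hold for all dyadic $t\ge T_1$ and all $\theta\in[0,\varepsilon]^\M$.
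\end{theorem}

Appendix~\ref{app} provides $T_1$ such that, for every $T_0$, the three statements hold on $[T_1,T_0]$ when $\varepsilon$ is small enough. It remains to prove the induction step for large $T$, uniformly in $\theta\in[0,1]^\M$. Until the end of Section~\ref{sec:boost} we therefore assume that $T$ is large, that the statements hold for dyadic $t\in[T_1,T/2]$, and that
\[
0\le\rho\le\tfrac12+1.1\,T^{-1/4}.
\]
The word regular means $(T,\rho)$-regular. Put $n_0=\lceil2T^\delta\rceil$ and $u_0=T^{-\alpha+\sigma/2}$.

We write $X\lesssim Y$ for $X\le T^{C\delta}Y$, with $C$ independent of $\delta$. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Polynomially many such events hold simultaneously w.o.p. By Markov's inequality, the conditional probability of a negligible event is w.o.p.\ negligible. Our variables have polynomially bounded moments, so negligible events may be discarded in expectations, and in martingale inequalities by truncation.

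For some events we need to record their cause as well as their probability. Let $(\F_s)$ be a filtration that reveals the labels of some fields one at a time, and then the marks in continuous time. For an event $A$ put
\[
A^*=\{\textstyle\sup_s\P(A\mid\F_s)>p_T^3\}.
\]

\begin{definition}
An event is \emph{basic} if it has probability at most $\exp(-T^{\delta/2})$, or if it is a translate of the event in $(D_t)$, without deletion, for some $t\in[T^\delta,T/2]$. An event is \emph{$T$-exceptional} if it is contained in one built from basic events by a bounded number of successive operations, each a union of at most $T^C$ events or the operation $*$. All translations are by at most $T^C$.
\end{definition}

Exceptional events are negligible, since $\P(A^*)\le\P(A)/p_T^3$ by Doob's inequality.

\begin{lemma}\label{lem:chain}
Let $\zeta$ be a field started at time $0$.

{\rm(i)} Let $t\in[T^\delta,T/2]$ be dyadic, $n\in[t,7T]$ and $r\le\rho+u_0$, and let $\tilde\zeta$ start at time $n-t$. Outside an exceptional event, $\tilde\zeta_n^{r-Ct^{-\alpha}}\subset\zeta_n^r\subset\tilde\zeta_n^{r+Ct^{-\alpha}}$ on $B(T^3)$.

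{\rm(ii)} There is an exceptional event $A$ with the following property. If $n\le3T$ and $\P(A\mid\F_n)\le p_T$, then every configuration between $\zeta_n^{\rho-u_0}$ and $\zeta_n^{\rho+u_0}$ is regular at every point of $B(T^3/2)$. Here $\F$ reveals $\zeta$ and the marks.

{\rm(iii)} For $1\le n\le3T$ and any $x$, the configuration $\zeta^\rho_n\setminus\{x\}$ is w.o.p.\ regular at $x$.
\end{lemma}
\begin{proof}
Between $\tilde\zeta$ and $\zeta$ insert fields whose ages at time $n$ run through the terms of $t,2t,4t,\dots,T/2,T,3T/2,2T,\dots$ that lie strictly between $t$ and $n$. Compare two consecutive fields using the events in $(D_{t'})$, where $t'$ is the smaller of $T/2$ and the age of the younger field. An inclusion valid on a large ball persists until time $n$ on a slightly smaller ball. The changes of density add up to $Ct^{-\alpha}$, and the densities used at scale $t'$ stay below $\rho_{t'}$. This proves (i).

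Let $A$ be the union of the failures in (i), over $n$, $t$ and $r=\rho\pm u_0$. Since $u_0+Ct^{-\alpha}\le t^{-\beta}$, part (ii) follows from monotonicity and the Markov property. For (iii), repeat the argument with a deletion at $(n,x)$.
\end{proof}

\begin{lemma}\label{lem:hered}
Let $\eta$ be regular. W.o.p., for all $n\in[n_0,4T]$ and $z\in B(T^2/2)$, the configuration $\eta_n$ has a hole within $T^{2\delta}$ of $z$, and it is $(t,\rho)$-regular at $z$ for every dyadic $t\in[T^\delta,T/2]$ with $n+4t\le4T$.
\end{lemma}
\begin{proof}
Let $t_1=\dce{T^\delta}$. W.o.p.\ $\eta_n$ is locally contained in a field of age $t_1$ and density $2/3$. That field starts with a hole within $T^{2\delta}/2$ of $z$, and holes are conserved and move at finite speed. This proves the first claim.

For the second, consider one of the events in the definition of $(t,\rho)$-regularity of $\eta_n$, involving a field of age $t'\ge t^\delta$. If $t'\ge t_1$, its unconditional probability is at most $p_T$. Otherwise compare with a field of age $t_1$ and use $(D_{t_1/2}),\dots,(D_{t'})$. Since $t_1^{-\beta}+Ct'^{-\alpha}\le t'^{-\beta}$ and $t'\ge T^{\delta^2}$, the probability is at most $2p_T$. Now apply Markov's inequality, noting that $p_T/p_t$ is negligible.
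\end{proof}

\subsection{Quenched estimates for walkers}
In this subsection $\eta$ is regular and $G=G^\eta$. Statements made w.o.p.\ hold simultaneously for all time intervals in $[0,3T]$ and all starting holes of size $O(T^{3/2})$.

\begin{lemma}\label{lem:clt}
There are vectors $b(t)$ and Gaussian laws $\Nn_t$ with covariance between $tI$ and $3tI$, not depending on $\eta$, such that w.o.p.:

{\rm(i)} $G_{s,s+t}(x,\cdot)$ gives negligible mass to $\{y:|y-x-b(t)|>T^{2\delta}\sqrt t\}$;

{\rm(ii)} $\mathcal W_1(G_{s,s+t}(x,x+\cdot),\Nn_t)\lesssim t^{(1-\gamma)/2}$ for dyadic $t\in[T^{3\delta},T]$.
\end{lemma}
\begin{proof}
(i) Let $t_1=\dce{T^\delta}$ and $t_*=\dfl{T^{1-\gamma}}$. Let $b(t)$ be the mean of $\nu_t$ for dyadic $t\in[t_1,t_*]$, and let $b(t)=(t/t_*)b(t_*)$ for larger dyadic $t$. By binary expansion and finite speed, it suffices to bound the deviation by $CT^\delta\sqrt t$ for dyadic $t\ge t_1$ and $s\ge n_0$.

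Write $Z_n=(\eta_n,X_n)$, and let $m_r(Z)$ be the mean displacement in time $r$ from the state $Z$. By Lemma~\ref{lem:hered} and $(H_r)$, w.o.p.\ $|m_r(Z_n)-b(r)|\le r^{1/2-a}$ for dyadic $r\in[t_1,t_*]$. Put $Y_r=\sum_{j<t/r}m_r(Z_{s+jr})$. Then $X_{s+t}-x-Y_{t_1}$ is a sum of $t/t_1$ martingale differences of size $O(T^\delta)$. Also
\[
Y_r-Y_{2r}=\sum_{j<t/2r}\Big(m_r(Z_{s+(2j+1)r})-\E\big[m_r(Z_{s+(2j+1)r})\mid Z_{s+2jr}\big]\Big)
\]
has differences of size $O(\sqrt r)$. Finally $Y_{t\wedge t_*}=b(t)+O(\sqrt t)$, because $\gamma=a/2$. Azuma's inequality at each of the $O(\log T)$ levels gives the bound.

(ii) Let $r=\dfl{t^{1-\gamma}}$, $k=t/r$ and $s_j=s+jr$. Replacing the $k$ factors of $G$ by $\nu_r$ one at a time gives
\[
\mathcal W_1\big(G_{s,s+t}(x,x+\cdot),\nu_r^{*k}\big)\le\sum_{j<k}\sum_yG_{s,s_j}(x,y)\,\mathcal W_1\big(G_{s_j,s_{j+1}}(y,y+\cdot),\nu_r\big).
\]
W.o.p.\ the $j$th term is $\lesssim\sqrt r$ by (i), and for $j\ge1$ its conditional mean at time $s_j$ is at most $2r^{1/2-a}$. By the Chernoff bound for adapted nonnegative variables, the sum is w.o.p.\ $\lesssim kr^{1/2-a}+\sqrt r\lesssim\sqrt r$.

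Let $\Nn_t$ have the mean and covariance of $\nu_r^{*k}$. Zhai's theorem \cite{Zhai} states that a sum of $k$ i.i.d.\ centered vectors of norm at most $\ell$ is within $5\sqrt d\,\ell(1+\log k)$ of the matching Gaussian in $\mathcal W_2$. Hence $\mathcal W_1(\nu_r^{*k},\Nn_t)\lesssim\sqrt r$.
\end{proof}

\begin{lemma}[Local limit]\label{lem:llt}
There is a constant $K$ such that the following holds. Let $T^{K\delta}\le r\le t\le T$ with $t$ dyadic. There are a time $n\le2t$, a number $r'\in[r,r^{1+\gamma}]$, and Gaussian densities $g,\hat g$ with covariances comparable to $tI$ and $r'I$, not depending on $\eta$, such that w.o.p.
\begin{equation}\label{eq:llt}
\sup_z\Big|\sum_yG_{s,s+n}(x,y)\,\hat g(z-y)-g(z-x)\Big|\lesssim t^{-d/2}r^{-\gamma/4}.
\end{equation}
If $r\le\sqrt t$ then $n\ge t$. Moreover, w.o.p.
\begin{equation}\label{eq:diag}
G_{0,k}(x,y)\lesssim(1+k)^{-d/2}\qquad(k\le2T).
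\end{equation}
\end{lemma}
\begin{proof}
Let $t_0=t$ and $t_{j+1}=\dfl{t_j^{1-\gamma/(2d+2)}}$. Let $J$ be the last index with $t_J\ge r$; it is bounded independently of $T$. Put $n_j=t_0+\dots+t_{j-1}$ and $\mu_j=G_{s,s+n_j}(x,\cdot)$. Let $g_j$ be the density of $\Nn_{t_j}*\dots*\Nn_{t_J}$.

Compare $\mu_{j+1}*g_{j+1}(z)$ with $\mu_j*g_j(z)$. By Lemma~\ref{lem:clt}, a unit of mass of $\mu_j$ contributes $\lesssim t_j^{(1-\gamma)/2}t_{j+1}^{-(d+1)/2}$ to the difference. Its contribution is negligible unless it lies in a certain ball of radius $\lesssim\sqrt{t_j}$, and that ball has mass $\lesssim t_j^{d/2}\|\mu_j*g_j\|_\infty$. Therefore
\[
\|\mu_{j+1}*g_{j+1}-\mu_j*g_j\|_\infty\lesssim t_j^{-\gamma/4}\|\mu_j*g_j\|_\infty .
\]
For $K$ large the relative errors are at most one. Summing gives \eqref{eq:llt} with $n=n_J$, $r'=t_J$, $g=g_0$ and $\hat g=g_J$. For \eqref{eq:diag}, take $r=T^{K\delta}$, $t=\dfl{k/2}$ and $s=k-n$. The case $t<r$ is trivial.
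\end{proof}

\begin{lemma}\label{lem:meet}
{\rm(i)} Let $t\in[T^{9K\delta},T/4]$ be dyadic. Two walkers started at time $0$ within distance $\sqrt t$ meet by time $3t$ with probability $\gtrsim t^{-d/2}$. In particular $(M_T)$ holds.

{\rm(ii)} W.o.p., $\E\big[\|G_{s,s+t}(x,\cdot)-G_{s,s+t}(y,\cdot)\|_1\,\big|\,\F_s\big]\lesssim|x-y|(1+t)^{-1/2}$.
\end{lemma}
\begin{proof}
(i) Use \eqref{eq:llt} with $r=T^{K\delta}$. The laws $\mu,\mu'$ of the two walkers at time $n$ satisfy $\int(\mu*\hat g)(\mu'*\hat g)\ge t^{-d/2}/C$. So conditionally independent walkers are within distance $r'$ at time $n$ with probability $\gtrsim t^{-d/2}$. By Lemma~\ref{lem:walker}, the same is true of the actual walkers. Now apply Lemma~\ref{lem:hered} and $(M_{t'})$ with $t'=\dce{r'^4}\lesssim1$.

(ii) By finite speed we may assume $s\ge n_0$. We couple two chains with kernel $G$ in steps. Let $D$ be their current distance, and let $D_*=T^{K'\delta}$ with $K'$ a large constant.

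If $D>D_*$, take a step of length $t'=\dfl{T^{2\delta}D^2}$ and use an optimal coupling for the metric $|\cdot|^{1-\delta}$. In this metric, the transport distance between two translates of $\Nn_{t'}$ at distance $D$ is at most
\[
CDt'^{-\delta/2}\le CT^{-\delta^2}D^{1-\delta}.
\]
The error in Lemma~\ref{lem:clt}(ii) is at most $D/100$. So the mean of $D^{1-\delta}$ is at least halved.

If $D\le D_*$, take a \emph{short} step of length $t''=\dce{D_*^4}$, with the chains independent until they meet. By $(M_{t''})$ they meet with conditional probability at least $t''^{-d}$. Their distance afterwards is $\lesssim1$.

Stop when the chains meet or when the next step would end after time $s+t$, and complete both chains using $G$. By optional stopping their final laws are the required ones. The expected number of short steps is $\lesssim1$. Hence the sum $Y$ of $D^{1-\delta}$ over all states visited satisfies $\E Y\lesssim|x-y|$. If the chains have not met, then $t\lesssim\sum D^2\le Y^{2/(1-\delta)}$. Markov's inequality concludes the proof.
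\end{proof}

\subsection{Density fluctuations and homogenization}
Throughout this subsection, $\varphi$ is a function with $|\varphi|\le1$ and Lipschitz constant $O(1/\ell)$, where $1\le\ell\le\sqrt T$.

\begin{lemma}\label{lem:duhamel}
Let $\eta,\xi$ be regular, with holes $x,x'\in B(T)$ respectively. Put
\[
q_n=\E\sum_yG^\xi_{0,n}(x',y)\,\mathbf 1\{\mathrm{dist}(y,\eta_n\triangle\xi_n)\le T^\delta\}.
\]
Then for $t\le2T$,
\[
\E\big|G^\eta_{0,t}\varphi(x)-G^\xi_{0,t}\varphi(x')\big|\lesssim\ell^{-1}\Big(1+|x-x'|+\sum_{n_0\le n<t}q_n\Big).
\]
\end{lemma}
\begin{proof}
We may assume $t>n_0$. Set $h_n=G^\eta_{n,t}\varphi$ on the holes of $\eta_n$, and extend it to other sites by its value at a nearest hole. Lemmas~\ref{lem:hered}, \ref{lem:clt}(i) and \ref{lem:meet}(ii) give, w.o.p.\ for $n\ge n_0$,
\[
\E\big[|h_n(y)-h_n(y')|\,\big|\,\F_n\big]\lesssim(1+|y-y'|)/\ell .
\]
Telescope $G^\xi_{0,n}h_n(x')$ from $n=n_0$ to $n=t$. The two ends differ from the quantities to be compared by $\lesssim(1+|x-x'|)/\ell$ in mean. The $n$th increment is
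\[
\sum_yG^\xi_{0,n}(x',y)\big[G^\xi_{n,n+1}h_{n+1}(y)-h_n(y)\big].
\]
If $\eta_n=\xi_n$ within distance $T^\delta$ of $y$, the bracket is negligible by finite speed. Otherwise it is at most the oscillation of $h_{n+1}$ within distance $T^{3\delta}$ of $y$, whose conditional mean is $\lesssim1/\ell$.
\end{proof}

\begin{proposition}[Concentration]\label{prop:conc}
Let $\eta=\{x:U(x)\le r(x)\}$, where $|r(x)-\rho|\le u_0$. Suppose that the support of $\varphi$ lies in $B(CT)$ and has diameter $\lesssim\sqrt T$. For $n\le2T$, outside an exceptional event,
\[
\Big|\sum_{y\in\eta_n}\varphi(y)-\E\sum_{y\in\eta_n}\varphi(y)\Big|\lesssim T^{d/4}\,\frac{\sqrt T}{\ell}.
\]
\end{proposition}
\begin{proof}
Let $M$ be the martingale of conditional expectations of the sum, and let $A$ be the event in Lemma~\ref{lem:chain}(ii). We first bound the jumps of $M$ outside $A^*$.

Consider a mark in $B(T^2)$ at a real time $s$, and let $k=\lceil s\rceil$. Let $\xi'$ and $\xi$ be the configurations at time $k$ with and without this mark. The jump is the conditional mean of $F(\xi')-F(\xi)$, where $F(\xi)=\E\sum_{y\in\Phi_{k,n}\xi}\varphi(y)$. Both $\P(A\mid\F_s)$ and $\P(A\mid\F_{s-})$ are at most $p_T^3$. So both configurations are regular at the site of the mark, except with conditional probability $2p_T^2$. If they differ, then $\xi\cup\{y\}=\xi'\cup\{x\}$ with $x,y$ w.o.p.\ within $T^\delta$ of the mark, and
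\[
F(\xi')-F(\xi)=\E\big[G^{\xi}_{0,n-k}\varphi(y)-G^{\xi'}_{0,n-k}\varphi(x)\big].
\]
The two backgrounds always differ in at most two sites. By \eqref{eq:diag} and Lemma~\ref{lem:duhamel}, the jump is $\lesssim1/\ell$. By Lemma~\ref{lem:clt}(i), it is negligible unless the mark lies in a deterministic space-time tube of volume $\lesssim T^{1+d/2}$.

Revealing a label $U(x)$ changes $M$ by at most $1$. The site $x$ is a hole with probability at least $1/3$, independently of the earlier labels. So, for $x\in B(T^2)$, the configuration $\eta\setminus\{x\}$ is conditionally regular at $x$ w.o.p. The change is therefore negligible except for $\lesssim T^{d/2}$ sites. Labels and marks outside $B(T^2)$ are handled by finite speed.

Thus the quadratic variation of $M$ is at most a deterministic $V\lesssim T^{1+d/2}\ell^{-2}$, with $V\ge1$, outside an exceptional event $A_1\in\F_\infty$. This event is the union of $A^*$ and a large deviation for the number of marks.

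Since $|M|\le T^C$, its quadratic variation has polynomially bounded conditional moments. So, at any stopping time at which $\P(A_1\mid\F_s)\le p_T^3$, the conditional variance of $M_\infty$ is at most $2V$. From such a time, $M$ moves by $3\sqrt V$ with conditional probability less than $1/2$. Outside $A_1^*$ the jumps are at most $\sqrt V$. Iterating,
\[
\P\big(\{|M_\infty-M_0|>4j\sqrt V\}\setminus A_1^*\big)\le2^{-j}.
\]
For $j=\lceil T^\delta\rceil$ this last event is basic.
\end{proof}

\begin{corollary}\label{cor:compare}
In Lemma~\ref{lem:duhamel} one has $q_n\lesssim n^{-\beta}$ for $n\ge n_0$. Hence the bound there is $\lesssim(|x-x'|+T^{1-\beta})/\ell$.
\end{corollary}
\begin{proof}
Let $t=\dfl{n\wedge(T/2)}$ and let $\zeta$ have age $t$ at time $n$. By regularity, w.o.p.\ $\eta_n\triangle\xi_n\subset\zeta_n^{\rho+t^{-\beta}}\setminus\zeta_n^{\rho-t^{-\beta}}$ on $B(T^2)$. Since $d/4>\beta$, Proposition~\ref{prop:conc} at scale $t$ shows that this set has at most $Ct^{d/2-\beta}$ points in each ball of radius $\sqrt t$. Combine this with \eqref{eq:diag} and Lemma~\ref{lem:clt}(i).
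\end{proof}

The quenched law of one walker can now be read off from a cloud of added particles, whose evolution is concentrated.

\begin{proposition}[Homogenization]\label{prop:H}
$(H_T)$ holds.
\end{proposition}
\begin{proof}
Let $\eta\not\ni0$ be regular, and let $\varphi$ be as in Proposition~\ref{prop:conc}. Put $D=T^{1/2-\kappa}$ and $\xi=\{U\le\rho\}$. Form $\xi'$ by adding the sites $x\in B(D)$ with $\rho<U(x)\le\rho+T^{-\alpha}$. Their number $N$ has mean $\bar N\asymp T^{-\alpha}D^d$.

Let $Z$ be the sum of $\varphi$ over $\xi'_T\setminus\xi_T$. All configurations between $\xi$ and $\xi'$ are w.o.p.\ regular. So Lemma~\ref{lem:walker}(ii) and Corollary~\ref{cor:compare} give
\[
\E|Z-\bar N\,G^\eta_{0,T}\varphi(0)|\lesssim\bar ND/\ell+\bar N^{1/2}.
\]
Proposition~\ref{prop:conc} gives $\E|Z-\E Z|\lesssim T^{d/4+1/2}/\ell$. This is $\lesssim\bar ND/\ell$, because $d/4>\alpha+(d+1)\kappa$. Consequently
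\begin{equation}\label{eq:test}
\E\big|G^\eta_{0,T}\varphi(0)-\E Z/\bar N\big|\lesssim T^{1/2-\kappa}/\ell ,
\end{equation}
and the centering does not depend on $\eta$.

Fix one regular $\eta^0\not\ni0$. Let $\nu_T$ be $\E G^{\eta^0}_{0,T}(0,\cdot)$, conditioned on the ball in Lemma~\ref{lem:clt}(i). Cover that ball by a Lipschitz partition of unity $(\varphi_j)$ of mesh $\ell=T^{1/2-\kappa/(d+2)}$. By \eqref{eq:test},
\begin{equation}\label{eq:W1}
\E\,\mathcal W_1(G^\eta_{0,T}(0,\cdot),\nu_T)\lesssim\ell+\sqrt T\sum_j\E|G^\eta_{0,T}\varphi_j(0)-\nu_T(\varphi_j)|\lesssim\ell .
\end{equation}
This is at most $T^{1/2-a}$. Finally, Lemma~\ref{lem:clt}(ii) shows that $\Cov(\nu_T)/T$ is within $T^{-\gamma/3}$ of $\Cov(\nu_r)/r$, where $r=\dfl{T^{1-\gamma}}$. Since $2T^{-\gamma/3}\le r^{-\gamma/3}$, the covariance condition follows.
\end{proof}

\section{The infinite-time regime}

\subsection{Annihilation of discrepancies}
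In this subsection put
\[
u=T^{-\alpha-\sigma},\qquad t=\dfl{T^{1-\sigma}},\qquad r=T^{2(\alpha+4\sigma)/d},
\]
and take $n,r',g,\hat g$ from Lemma~\ref{lem:llt}. Call two sites \emph{close} if their distance is at most $2T^\delta\sqrt{r'}$. By Lemma~\ref{lem:meet}(i), close walkers in a regular background meet within a time $w\lesssim r'$ with probability at least $q\gtrsim r'^{-d/2}$. Since $(1+2/d)\alpha\le11/12$,
\begin{equation}\label{eq:rate}
w/q\le T^{0.93}.
\end{equation}

\begin{lemma}\label{lem:cloud}
Let $\xi^-\subset\xi^+$. Suppose that every configuration between them is regular at $z$, and that $(\xi^+-\xi^-)*g\le3u_0$ on $z+B(T^{3/2})$. Then for any $\eta,\xi$ between them, w.o.p.
\[
\big|(\xi_n-\eta_n)*\hat g(z)-(\xi-\eta)*g(z)\big|\le u/4 .
\]
\end{lemma}
\begin{proof}
It suffices to take $\eta=\xi^-$ and to prove the bound $u/8$. Decompose $\xi\setminus\xi^-$ into walkers as in Lemma~\ref{lem:walker}(ii); by finite speed, only those starting in $z+B(T^{3/2})$ matter. By Lemma~\ref{lem:clt}(i), all but $\lesssim u_0t^{d/2}$ of them contribute negligibly.

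By \eqref{eq:llt}, the conditional means of $\hat g(z-X^i_n)$ add up to $(\xi-\xi^-)*g(z)$, with an error $\lesssim u_0r^{-\gamma/4}\le uT^{-3\sigma}$. Each term is at most $Cr^{-d/2}$, and the means add up to at most $4u_0$. The martingale Bernstein inequality therefore bounds the fluctuation by $\lesssim(u_0r^{-d/2})^{1/2}=uT^{-3\sigma/4}$.
\end{proof}

\begin{proposition}[Ordering]\label{prop:order}
For fields $\zeta,\tilde\zeta$ started in $[-T,0]$, the event $\{0\in\zeta_T^\rho\setminus\tilde\zeta_T^{\rho+u}\}$ is $T$-exceptional.
\end{proposition}
\begin{proof}
Write $\zeta^\pm=\zeta^{\rho\pm u_0}$. At time $T/2$, let $(\eta,\xi)$ equal $(\zeta^\rho,\tilde\zeta^{\rho+u})$ on $B(T^2)$ and $(\zeta^-,\zeta^+)$ elsewhere, and let both evolve. By finite speed it suffices to show that $\eta_T\subset\xi_T$ outside an exceptional event. For $k\in[T/2,T]$, let $\mathcal A_k\in\F_k$ be the event that:
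\begin{itemize}
\item $\eta_k$ and $\xi_k$ lie between $\zeta^-_k$ and $\zeta_k^+$, and $\eta_k\setminus\xi_k\subset B(2T^2)$;
\item every configuration between $\zeta_k^-$ and $\zeta_k^+$ is regular at all points of $B(4T^2)$;
\item $(\xi_k-\eta_k)*g\ge u/2$ and $(\zeta^+_k-\zeta_k^-)*g\le3u_0$ on $B(4T^2)$.
\end{itemize}
The failure of some $\mathcal A_k$ is exceptional. The first two items follow from Lemma~\ref{lem:chain}, which also gives $\eta_k\subset\zeta_k^\rho$ and $\xi_k\supset\tilde\zeta_k^{\rho+u}$ on $B(5T^2)$. The third then follows from Proposition~\ref{prop:conc}, whose error for a truncation of $g$ is $\lesssim t^{-d/2}T^{d/4+\sigma/2}\ll u$.

Suppose that $\mathcal A_{k-n}$ and $\mathcal A_k$ hold. By Lemma~\ref{lem:cloud}, apart from a conditionally negligible event, $(\xi_k-\eta_k)*\hat g\ge u/4$ on $B(3T^2)$. Let $\bar g$ be $\hat g$ cut off at distance $T^\delta\sqrt{r'}$ from its mean. Then $(\eta_k\setminus\xi_k)*\bar g\le(\xi_k\setminus\eta_k)*\bar g$ on that ball.

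For $S\subset\eta_k\setminus\xi_k$, sum this inequality over the support of $S*\bar g$. It shows that at least $|S|$ sites of $\xi_k\setminus\eta_k$ are close to $S$. By Hall's marriage theorem, the sites $x_i$ of $\eta_k\setminus\xi_k$ can be matched with distinct close sites $y_i$ of $\xi_k\setminus\eta_k$.

Move the particles from $x_i$ to $y_i$ one at a time. This leads from $\eta_k$ to a subset of $\xi_k$. Two consecutive configurations consist of one regular background together with the walker from $x_i$ or from $y_i$. The triangle inequality therefore gives
\begin{equation}\label{eq:decay}
\E\big[\,|\eta_{k+w}\setminus\xi_{k+w}|\;\big|\,\F_k\big]\le(1-q)\,|\eta_k\setminus\xi_k| .
\end{equation}

Now cut $[T/2,T]$ into intervals of length $3t$, and apply \eqref{eq:decay} throughout the last third of each. By \eqref{eq:rate}, given the past at the start of an interval, the probability that all its events $\mathcal A_k$ hold and $\eta\not\subset\xi$ at its end is at most $1/2$. Once $\eta\subset\xi$, the inclusion persists. So the event that all $\mathcal A_k$ hold and $\eta_T\not\subset\xi_T$ has probability at most $2^{-\lfloor T^\sigma/6\rfloor}$, and it is basic.
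\end{proof}

The next lemma says that a few misplaced particles are absorbed, wherever they are put.

\begin{lemma}\label{lem:dissolve}
Let $\zeta$ start at time $0$ and let $\rho\ge u$. Let $S\subset B(T^2)$ be a random set with $|S|\le T^\sigma$, chosen without knowledge of the marks after time $T/2$. Then w.o.p.
\[
\Phi_{T/2,T}\big(\zeta_{T/2}^{\rho-u}\cup S\big)\subset\zeta^\rho_T\subset\Phi_{T/2,T}\big(\zeta_{T/2}^{\rho+u}\setminus S\big).
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:conc} and Lemma~\ref{lem:cloud}, w.o.p.\ the following holds at all times in $[T/2,T]$. Each of $\zeta^\rho\setminus\zeta^{\rho-u}$ and $\zeta^{\rho+u}\setminus\zeta^\rho$ has at least $ur^{d/2}/C>|S|$ points close to every site of $B(2T^2)$.

Write either desired inclusion as $\eta\subset\xi$. If $x\in\eta_k\setminus\xi_k$, there is thus a close site $y\in\xi_k\setminus\eta_k$. For the first inclusion use the background $\eta_k\cap\xi_k$, which is regular at $x$ by Lemma~\ref{lem:chain}(ii). For the second use $\zeta_k^\rho\setminus\{x\}$, which is regular at $x$ by Lemma~\ref{lem:chain}(iii). If the walkers from $x$ and $y$ meet, then $|\eta\setminus\xi|$ decreases, by \eqref{eq:contr}. This happens with probability at least $q$ in each period $w$. Since $T^\sigma w/q\le T^{0.94}$, the claim follows.
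\end{proof}

\subsection{Recovering the tail bound}\label{sec:boost}
Proposition~\ref{prop:order} has a better exponent than $(D_T)$ requires, but its probability bound is inherited from the scale $T^\delta$. We repair this by tracing every failure back to a few small space-time cells and resampling them.

\begin{proposition}\label{prop:D}
$(D_T)$ holds.
\end{proposition}
\begin{proof}
Let $\zeta,\tilde\zeta$ and $\rho$ be as in $(D_T)$. Put
\[
t=\dfl{T^{1-\sigma}},\qquad R=\lfloor T^{\sigma/(4d+8)}\rfloor,\qquad\rho'=\rho+\tfrac12T^{-\alpha},\qquad u'=(2t)^{-\alpha-\sigma}.
\]
Cut $[T/2,T]$ into windows of length $2t$, and start a new field $\chi$ at the beginning of each. Let $S_j$ be the set of sites of $B(t^2)$ which, at the midpoint of window $j$, belong to
\[
\big(\zeta^\rho\setminus\chi^{\rho'-u'}\big)\cup\big(\chi^{\rho'+u'}\setminus\tilde\zeta^{\rho+T^{-\alpha}}\big).
\]

\emph{Step 1: localization.} Ignore the deletion for now. Compare the fields through intermediate fields of dyadic ages, using Proposition~\ref{prop:order} at scales between $t$ and $T$. The total change of density is $Ct^{-\alpha-\sigma}\ll T^{-\alpha}$. So the event that some $S_j$ is nonempty lies in a polynomial union of events that are exceptional at these scales.

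Whenever a basic event from $(D_{t'})$ with $t'>R$ appears, replace it by the $t'$-exceptional event given by Proposition~\ref{prop:order}. This terminates after at most $\log_2T$ rounds. The resulting expression has depth $O(\log T)$ and $N\le\exp(C\log^2T)$ leaves.

Each leaf either has probability at most $\exp(-R^{\delta/2})$, or comes from $(D_{t'})$ with $R^\delta\le t'\le R$. By finite speed, a leaf of the second kind lies in the union of an event of the first kind and a \emph{local} event of probability at most $2\exp(-R^{\lambda\delta})$. Here local means determined by the labels and marks in a space-time cube of side $R^2$.

Next distribute the stars over the unions, using
\[
\Big(\bigcup_{i\le 2N}A_i\Big)^*\subset\bigcup_i\big\{\textstyle\sup_s\P(A_i\mid\F_s)>p_T^3/2N\big\}.
\]
Our filtrations reveal independent coordinates, so this operation preserves locality. By Doob's inequality it multiplies probabilities by at most $\exp(C\log^4T)$ in total.

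Partition space-time into cells of side $R^2$, and call a cube of $2^{d+1}$ cells a block. We have shown that
\[
\{\text{some }S_j\ne\emptyset\}\subset A_0\cup\bigcup_QA_Q,\qquad\P(A_0)\le e^{-R^{\delta/2}/2},\qquad\P(A_Q)\le p:=e^{-R^{\lambda\delta}/2}.
\]
Here $Q$ runs over at most $T^C$ blocks, and $A_Q$ depends only on the data in $Q$.

\emph{Step 2: resampling.} Call $Q$ \emph{active} if, for some subfamily of its cells, the conditional probability of $A_Q$ given the data in those cells exceeds $\sqrt p$. A block is active with probability at most $C\sqrt p$, and disjoint blocks are independent. With $k=\lceil R^{\delta/4}\rceil$, more than $k$ blocks are therefore active with probability at most $(T^C\sqrt p)^{k/C}\le e^{-k}$.

Let $\Sigma$ be the set of cells of the active blocks. Let $\omega^\Sigma$ be the data $\omega$ with these cells resampled independently. Given $\omega$, each $A_Q$ occurs for $\omega^\Sigma$ with probability at most $\sqrt p$. For active $Q$ this holds because all of $Q$ is resampled, and for other $Q$ it holds by definition. For each fixed $\Sigma$ the resampled data have the original law, so
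\[
\P\big(|\Sigma|\le2^{d+1}k,\ \omega^\Sigma\in A_0\big)\le T^{Ck}\P(A_0)\le e^{-k}.
\]

Hence, with probability at least $1-Ce^{-k}$, some change of $\omega$ in at most $2^{d+1}k$ cells makes all $S_j$ empty, and these cells contain at most $CR^{2d+2}$ marks each, before and after the change. By \eqref{eq:contr}, changing one mark or label affects at most two sites of any configuration. The same is true of the deletion. So for the original data, with the deletion restored,
\[
|S_j|\le CkR^{2d+2}\le t^\sigma\qquad\text{for all }j .
\]

\emph{Step 3: absorption.} In each window without the deletion, apply Lemma~\ref{lem:dissolve} at scale $2t$ to $\chi$, $\rho'$ and $S_j$. Given the past, the probability that $|S_j|\le t^\sigma$ and the conclusion of the lemma fails is at most $1/2$. One success gives $\zeta^\rho\subset\chi^{\rho'}\subset\tilde\zeta^{\rho+T^{-\alpha}}$ on $B(t^2/2)$ at the end of the window. The outer inclusion then persists at the origin until time $T$. The total probability of failure is at most $Ce^{-k}+2^{-T^\sigma/5}\le\exp(-T^\lambda)$.
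\end{proof}

Lemma~\ref{lem:meet}(i) and Propositions~\ref{prop:H} and \ref{prop:D} complete the induction and prove Theorem~\ref{thm:multi}.

\subsection{Steady states}\label{sec:steady}
Exchanging particles and holes reverses the arrows and turns $\M$ into another family of rules. From now on $\varepsilon$ is so small that Theorem~\ref{thm:multi} holds for both families.

\begin{theorem}[Steady states]\label{thm:steady}
Let $d\ge3$ and let $\M$ be a finite family of rules. There is $\varepsilon>0$ such that the following holds for all $\theta\in[0,\varepsilon]^\M$.

{\rm(i)} For every $\rho\in[0,1]$ there is exactly one translation-ergodic stationary measure $\mu^\theta_\rho$ of density $\rho$. Every translation-invariant stationary measure is a mixture of these.

{\rm(ii)} The measures $\pi_\rho P^\theta_t$ and $\mu_\rho^\theta$ have a translation-invariant coupling in which the density of disagreements is at most $Ct^{-0.55}$, uniformly in $\rho$ and $\theta$.
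\end{theorem}
\begin{proof}
Start a field at each time $-n$, and let $U^n(x)=\inf\{\rho:x\in\zeta_0^\rho\}$ for that field. This variable is uniform on $[0,1]$. Apply $(D_t)$ and its particle--hole image on a grid of densities of mesh $t^{-\alpha}$. For $t\le n\le2t$ we get $|U^n(x)-U^t(x)|\le Ct^{-\alpha}$, except with stretched exponentially small probability. So $U^n$ converges almost surely to a family $U^\infty$ with uniform marginals, and $|U^n(x)-U^\infty(x)|\le Cn^{-\alpha}$ with the same kind of exception.

Let $\mu_\rho$ be the law of $\{U^\infty\le\rho\}$. It has density $\rho$. It is ergodic, being a factor of i.i.d.\ variables. It is invariant under $P_1$, being the limit of $\pi_\rho P_n$.

The rest is Liggett's coupling argument. Let $\mu$ be invariant under translations and under $P_1$. Evolve $\eta\sim\mu$ and the sets $\xi^r=\{U^\infty\le r\}$, for rational $r$, with the same marks. Take a Ces\`aro limit over integer times. Under the limit law, the density of $\eta\setminus\xi^r$ is constant in time. If discrepancies of both signs coexisted, arrows would annihilate a closest opposite pair with positive probability, and that density would decrease. So $\eta$ is almost surely comparable with every $\xi^r$.

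The empirical density $\rho(\eta)$ is translation invariant, and hence independent of the ergodic family $(\xi^r)$. It follows that $\eta=\{U^\infty\le\rho(\eta)\}$, and that $\mu$ is a mixture of the $\mu_\rho$. Applied to the ergodic measure $\mu_\rho P_s$, this gives $\mu_\rho P_s=\mu_\rho$ for all real $s\ge0$. This proves (i). Part (ii) follows from the bound on $U^n-U^\infty$ and from \eqref{eq:contr}.
\end{proof}

\section{Sensitivity indices and path-space bounds}

For a local function $f$ put
\[
D_{t,y}(\eta)=\sum_z\big[P_tf_z(\eta^{0y})-P_tf_z(\eta)\big],
\]
so that $W_y=\int_0^\infty D_{t,y}\,dt$ in \eqref{eq:response}. Lemma~\ref{lem:meet}(ii) alone would give a decay of about $t^{-1/2}$. We improve this to an integrable rate.

\begin{lemma}\label{lem:dipole}
Fix $f$ and $y$. Uniformly in $\theta\in[0,\varepsilon]^\M$ and $\rho\in[0,1]$,
\[
\|D_{t,y}\|_{L^2(\mu)}\le C(1+t)^{-1.01}.
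\]
This holds for $\mu=\pi_\rho P_s$ whenever $s,t\ge0$ and $s+t$ is an integer, and for $\mu=\mu_\rho$ and all $t\ge0$.
\end{lemma}
\begin{proof}
By symmetry, assume $\rho\le1/2$. The sum $\psi(\eta,x)=\sum_z[f_z(\eta\cup\{x\})-f_z(\eta)]$ is a bounded local function of $\eta$ seen from $x$. Let $h_t(\eta,x)=\E\,\psi(\eta_t,X_t)$. If $0\in\eta$ and $y\notin\eta$, then
\begin{equation}\label{eq:Dh}
D_{t,y}(\eta)=h_t(\eta\setminus\{0\},y)-h_t(\eta\setminus\{0\},0).
\end{equation}
The opposite case is symmetric.

Let $\Omega(T)$ be the supremum of $|h_t(\eta,0)-h_t(\xi,0)|$ over integers $t\in[T/2,T]$ and $(T,\rho)$-regular $\eta,\xi\not\ni0$. Suppose that $\Omega(T)\le CT^{-b}$ for all large $T$, which is true for $b=0$. For regular $\eta$ we claim that w.o.p., for $n+t\le T$,
\begin{equation}\label{eq:grad}
|h_t(\eta_n,x)-h_t(\eta_n,x')|\lesssim|x-x'|(1+t)^{-1/2-b}.
\end{equation}
This is trivial if $t\le 2n_0$. Otherwise split the time in half. Lemma~\ref{lem:meet}(ii) bounds the distance between the two kernels over the first half. By Lemma~\ref{lem:hered}, the function they integrate has oscillation at most $\Omega(\dce{\lfloor t/2\rfloor})$.

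Now suppose $b\le0.48$. Repeat the telescoping in Lemma~\ref{lem:duhamel} in expectation, with $h_{t-n}(\eta_n,\cdot)$ as the function at time $n$. By \eqref{eq:grad} and Corollary~\ref{cor:compare},
\[
|h_t(\eta,0)-h_t(\xi,0)|\lesssim T^{-1/2-b}+\sum_{n=n_0}^tn^{-\beta}(1+t-n)^{-1/2-b}\lesssim T^{-b-(\beta-1/2)} .
\]
So $b$ may be replaced by $b+0.04$. Thirteen steps give $b=0.52$. The exponent in \eqref{eq:grad} is then $1.02$, which leaves room for the factor $T^{C\delta}$.

Finally let $\eta=\zeta^\rho_s$ in \eqref{eq:Dh}, and run the dynamics until the next integer time $n$. The background is then $\zeta^\rho_n$ with one particle removed, and w.o.p.\ both walkers lie in $B(T^\delta)$. Choose $T$ so that the remaining time lies in $[T/2,T]$. Since $(D_{t'})$ is now known at all large scales, chaining over dyadic ages proves Lemma~\ref{lem:chain}(iii) for every $n\ge1$. So the background is w.o.p.\ regular, and \eqref{eq:grad} gives the bound. For $\mu_\rho$, let $s\to\infty$ with $s+t$ an integer.
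\end{proof}

For interior $\theta$, the path Fisher information of \cite{DKPP} per unit volume is
\[
\FIM(P^\theta)=\sum_y\mu^\theta_\rho\big[c^\theta\,\nabla_\theta\log c^\theta\,(\nabla_\theta\log c^\theta)^T\big],\qquad c^\theta=c^\theta(0,y,\cdot).
\]
The corresponding integrated autocorrelation time, for the stationary process, is
\[
\tau(f)=\lim_{t\to\infty}\frac1t\sum_z\E\,\Cov\Big(\int_0^tf(\eta_s)ds,\int_0^tf_z(\eta_s)ds\;\Big|\;\eta_0\Big).
\]
Conditioning on $\eta_0$ removes the fluctuations of the conserved total mass.

\begin{theorem}[Linear response]\label{thm:response}
In the setting of Theorem~\ref{thm:steady}, let $\rho\in[0,1]$ and let $f$ be local. Then $\theta\mapsto\mu^\theta_\rho(f)$ is $C^1$ on $[0,\varepsilon]^\M$. Its derivative is given by \eqref{eq:response}, where the integral converges absolutely in $L^2(\mu^\theta_\rho)$. The limit $\tau(f)$ exists and is finite. For interior $\theta$,
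\[
|S_{f,v}(\mu_\rho^\theta)|\le\sqrt{\tau(f)}\,\sqrt{v^T\FIM(P^\theta)v}.
\]
\end{theorem}
\begin{proof}
For integer $n$, Duhamel's formula and translation invariance give
\[
v\cdot\nabla_\theta\,\pi_\rho P^\theta_n(f)=\int_0^n\sum_y\pi_\rho P^\theta_{n-t}\big[v\cdot\nabla_\theta c^\theta(0,y,\cdot)\,D_{t,y}\big]dt .
\]
By finite speed, all sums converge and this expression is continuous in $\theta$. By Lemma~\ref{lem:dipole}, the integrand is $O((1+t)^{-1.01})$. For fixed $t$ it converges as $n\to\infty$, uniformly in $\theta$, by Theorem~\ref{thm:steady}(ii). So the derivatives converge uniformly, which proves the first two assertions.

Writing the two time integrals in the definition of $\tau(f)$ as martingales over the jumps, and summing over translations, gives
\[
\sum_z\E\,\Cov\Big(\int_0^tf,\int_0^tf_z\;\Big|\;\eta_0\Big)=\int_0^t\sum_y\mu^\theta_\rho\Big[c^\theta(0,y,\cdot)\Big(\int_0^sD_{r,y}\,dr\Big)^2\Big]ds .
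\]
Hence $\tau(f)=\sum_y\mu_\rho^\theta[c^\theta(0,y,\cdot)W_y^2]<\infty$. The bound is the Cauchy--Schwarz inequality applied to \eqref{eq:response}.
\end{proof}

\section{Demonstration examples}

For a list $(y_1,\dots,y_k)$ of distinct nonzero sites, consider the map that sends a particle at the origin to the first empty site of the list. It equals $a_{0y_k}\circ\dots\circ a_{0y_1}$, so it is a rule. It contributes $\eta(0)\eta(y_1)\cdots\eta(y_{i-1})(1-\eta(y_i))$ to the rate of a jump from $0$ to $y_i$. Both examples are built from such lists.

\subsection{An open set of exclusion processes}
Fix a finite set $\Lambda\not\ni0$ containing the unit vectors, and let $\M$ consist of all lists in $\Lambda$. Consider the vector space of all translation-covariant rates of the form
\[
c(0,y,\eta)=\eta(0)(1-\eta(y))\,k_y(\eta\cap\Lambda),\qquad y\in\Lambda,
\]
with arbitrary functions $k_y$. By induction on their length, the lists span this space. The image of $(0,\varepsilon)^\M$ is therefore an open subset of it, with symmetric exclusion in its closure. On this set, Theorems~\ref{thm:steady} and \ref{thm:response} hold, and the latter applies to every direction of perturbation in the space. No algebraic relation between the rates is needed.

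\subsection{The Katz--Lebowitz--Spohn model}
Let $H(\eta)=J\sum_{\langle x,y\rangle}\eta(x)\eta(y)$ with $J\ge0$, where the inverse temperature is absorbed in $J$. Let $N_x(\eta)$ be the number of occupied neighbors of $x$. In a field $E\in\R^d$, the Arrhenius rates
\[
c^E(x,y,\eta)=\eta(x)(1-\eta(y))\exp\big\{JN_x(\eta)+\tfrac12E\cdot(y-x)\big\},\qquad|x-y|=1,
\]
satisfy local detailed balance. The current in direction $i$ is $j^E_i=c^E(0,e_i,\cdot)-c^E(e_i,0,\cdot)$.

\begin{corollary}[Green--Kubo formula]\label{cor:KLS}
Let $d\ge3$. There is $\varepsilon_0>0$ such that, for $0\le J<\varepsilon_0$ and $|E|<\varepsilon_0$, the model has exactly one translation-ergodic steady state $\mu^E_\rho$ at each density $\rho$. Its local expectations are $C^1$ in $E$, and
\[
\frac{\partial}{\partial E_k}\,\mu_\rho^E(j^E_i)\Big|_{E=0}=\delta_{ik}\,\mu^0_\rho\big[c^0(0,e_i,\cdot)\big]-\int_0^\infty\sum_z\mu_\rho^0\big[(j^0_k)_z\,P^0_tj^0_i\big]\,dt .
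\]
Here $\mu^0_\rho$ is the Gibbs measure of density $\rho$, and $P^0_t$ is the semigroup at zero field.
\end{corollary}
\begin{proof}
Let $\M$ consist of the lists of unit vectors. For a list $Y=(y_1,\dots,y_k)$ put
\[
\Pi(Y)=\Big(1+\frac\varepsilon2\Big)e^{E\cdot y_k/2}\,\frac{(e^J-1)^{k-1}}{(k-1)!},
\]
and give $Y$ the rate $\Pi(Y)-\sum_{y\notin Y}\Pi(Y,y)$. The lists that begin with $Y$ then have total rate $\Pi(Y)$. By the binomial formula, the resulting jump rates are $(1+\varepsilon/2)c^E$.

For small $J$ and $E$, lists of length one have rates in $[1,1+\varepsilon]$, and the others have rates in $[0,\varepsilon]$. So, after a constant time change, Theorems~\ref{thm:steady} and \ref{thm:response} apply with $\theta$ a smooth function of $E$. For small $J$ there is an ergodic Gibbs measure at each density. It is reversible at $E=0$, so it equals $\mu_\rho^0$.

Differentiating $j_i^E$ itself gives the first term of the formula. For the second, note that $\partial_{E_k}c^E(x,y,\cdot)=\frac12(y-x)_k\,c^0(x,y,\cdot)$ at $E=0$. With $F=P_t^0j_i^0$, detailed balance gives
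\[
\sum_{x,y}\tfrac12(y-x)_k\,\mu^0_\rho\big[c^0(x,y,\eta)\big(F(\eta^{xy})-F(\eta)\big)\big]=-\sum_z\mu_\rho^0\big[(j_k^0)_z\,F\big].
\]
Inserting this in \eqref{eq:response} finishes the proof.
\end{proof}

\section{Conclusions}
For order-preserving perturbations of symmetric exclusion in $d\ge3$, the assumptions behind the infinite-time sensitivity bound are now theorems. There is no phase separation, the steady state at each density is unique and differentiable in the rates, and the autocorrelation time per unit volume is finite. The argument uses neither a formula for the steady state nor a spectral gap.

Two natural problems remain open here. In $d=2$ the density fluctuations are of order $t^{-1/2}$, which is exactly the threshold that our induction must beat. Without order preservation the contraction \eqref{eq:contr} fails, and with it our control of rare events.

\appendix
\section{The initial scales}\label{app}

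When $\theta=0$, a walker is a simple random walk $X$ with rate one across each edge. Two walkers jump independently while they occupy different sites. The difference of two nested configurations is again a symmetric exclusion process. We use Liggett's inequality \cite[Proposition VIII.1.7]{Liggett}: for symmetric exclusion and finitely supported $\varphi$,
\begin{equation}\label{eq:liggett}
\E\exp\sum_{y\in\eta_t}\varphi(y)\le\prod_{x\in\eta}\E_x\,e^{\varphi(X_t)} .
\end{equation}
Thus particle counts obey the Chernoff bounds for independent particles.

\begin{lemma}
Let $\theta=0$ and let $T$ be large.

{\rm(i)} $(M_T)$ holds for every background, with the bound $2T^{-d}$.

{\rm(ii)} $(H_T)$ holds with the bound $T^{1/2-a}/2$ for every $\eta\not\ni0$ that has a hole within $2T^{2\delta}$ of each point of $B(T^2/2)$.

{\rm(iii)} $(D_T)$ holds with the bound $\exp(-T^{1/200})$.
\end{lemma}
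\begin{proof}
Part (i) is the local limit theorem for simple random walk.

(ii) Let $\nu_T$ be the law of the walk conditioned on $B(T^{1/2+\delta})$. Let $X,X'$ be conditionally independent chains with kernel $G^\eta$. They jump simultaneously only when they coincide. The martingales given by the heat equation therefore yield
\[
\mathrm{Var}\big(G^\eta_{0,T}\varphi(0)\big)=\Cov\big(\varphi(X_T),\varphi(X'_T)\big)\le C\ell^{-2}\,\E\int_0^T\mathbf 1\{X_s=X_s'\}\,ds .
\]
By \eqref{eq:liggett}, w.o.p.\ there is a hole within $T^{4\delta}$ of $X$ at every integer time. A third conditionally independent chain started from that hole becomes adjacent to $X$ within time $T^{8\delta}$ with probability $\gtrsim1$. At that moment $X$ has an empty neighbor. So with probability at least $1/C$ the chains $X,X'$ separate and, by transience, never meet again. The expected time together is thus $\lesssim1$. This is stronger than \eqref{eq:test}, and \eqref{eq:W1} concludes the proof.

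(iii) Work in a subinterval of $[0,T]$ of length $T/3$ that avoids the deletion. Let $\eta=\zeta^\rho$ and $\xi=\tilde\zeta^{\rho+u}$, where $T^{-\alpha}\le u\le u_1$. Suppose that from some time on, and on $B(T^3)$, the set $\eta\triangle\xi$ lies between two levels of $\zeta$ that differ by $u_1$. Suppose also that
\[
V:=T^{0.01}u_1/u^2\le T^{0.92}.
\]
We claim that $\eta\subset\xi$ on $B(T^2/2)$ after a further time $T/10$, except with probability $\exp(-T^{0.008})$.

At each time, each field has a product law, up to one deleted particle. Let $k_s$ be the heat kernel at time $s=\lceil T/100\rceil$. Hoeffding's inequality gives $(\xi-\eta)*k_s\ge u/2$ and $(\eta\triangle\xi)*k_s\le2u_1$ at all relevant sites and times. Apply \eqref{eq:liggett} over the next $s$ units of time to the differences between $\xi$ and $\eta\cap\xi$, and between $\eta$ and $\eta\cap\xi$. A given cube of volume about $V$ then contains at least as many particles of $\xi$ as of $\eta$, except with probability $\exp(-u^2V/Cu_1)$.

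Discard at the outset the particles of $\eta\setminus\xi$ outside $B(T^2)$, and match the others with sites of $\xi\setminus\eta$ inside these cubes. A matched pair meets within time $CV^{2/d}$ with probability at least $V^{2/d-1}/C$. As in \eqref{eq:decay}, the mean of $|\eta\setminus\xi|$ decays at rate $1/(CV)$. This proves the claim. By a union bound, it extends to any ball of polynomial radius.

Use the claim first with $u_1=1$ and $u=T^{-0.2}$, in both directions. This supplies its hypothesis for $u_1=3T^{-0.2}$ and $u=T^{-\alpha}$, where $V=3T^{0.91}$. The resulting inclusion persists until time $T$, also through a later deletion.
\end{proof}

Choose $T_1$ so large that the lemma holds for $T\ge T_1$. For any $\theta\in[0,1]^\M$, a regular configuration has the holes required in (ii). This follows from finite speed and the first part of Lemma~\ref{lem:hered}, whose proof uses no induction hypothesis.

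Given $T_0$, the probability that a mark from $\M$ occurs in $[-T_0,T_0]\times B(T_0^3)$ tends to zero with $\varepsilon$. In the absence of such marks, the relevant part of the dynamics agrees with symmetric exclusion, up to finite-speed errors. The margins in the lemma absorb both errors, uniformly in the configurations and densities. Hence $(D_t)$, $(H_t)$ and $(M_t)$ hold on $[T_1,T_0]$ for small $\varepsilon$, as required in Section~\ref{sec:scale}.

\end{document}
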